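\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\pr}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Th}{\Theta}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{H\"older Continuous Solutions of Incompressible Elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

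\begin{document}
\maketitle

\begin{abstract}
We study the motion of an incompressible neo-Hookean solid in two and three dimensions. Every plane wave of this system solves the linear wave equation and exerts no mean stress. We prove that the system is nevertheless flexible in the class $C^{1,\alpha}$, $\alpha=1/4000$. Every smooth solution, including the state of rest, has infinitely many continuations in this class, and there are solutions with strictly decreasing energy. In three dimensions, every smooth volume preserving motion with constant momentum is a uniform limit of $C^{1,\alpha}$ solutions, and all smooth initial data, of any size, have global weak solutions. The stress that drives the construction arises at fourth order in the interaction of two crossing shear waves.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper addresses the existence and uniqueness of weak solutions for the basic model of rubber elasticity, the {\em incompressible neo-Hookean solid}. Let $d\in\{2,3\}$ and $\T^d=(\R/2\pi\Z)^d$. A {\em motion} is a $C^1$ map $X(t,y)$ such that $X(t,y)-y$ is periodic in $y$ and each $X(t,\cdot)$ is a volume preserving diffeomorphism. The equations are
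\begin{equation}\label{eq:el}
\pr_t^2X-\Delta X+\dv(P\cof\nabla X)=0,\qquad \det\nabla X=1 .
\end{equation}
In terms of the Eulerian fields $u=\pr_tX\circ X^{-1}$, $F=\nabla X\circ X^{-1}$ and $p=P\circ X^{-1}$, the first equation reads
\begin{equation}\label{eq:eul}
\pr_tu+\dv(u\otimes u-FF^T)+\nabla p=0,
\end{equation}
and $u$ and the columns of $F$ are divergence free. A {\em weak solution} is a motion that satisfies \eqref{eq:el} in the sense of distributions with a continuous pressure $P$. Weak solutions conserve the momentum $\int\pr_tX\,dy$. Smooth solutions also conserve the energy
\[
\EE[X](t)=\frac12\int_{\T^d}\Big(|\pr_tX|^2+\sum_j|\pr_{y_j}X|^2\Big)\,dy .
\]

Smooth solutions exist locally in time \cite{ES,Eb}, and the local theory has been extended to lower Sobolev regularity in \cite{AK}. On the whole space, small localized data give global smooth solutions in three dimensions \cite{Eb,ST} and in two \cite{Le}. These results rest on a strong null structure: the system is linearly degenerate, and its shear waves travel at unit speed in the variable $y$ whatever the deformation. Much less is known about weak solutions. Global existence and uniqueness in multidimensional elastodynamics is one of the open problems listed by Ball \cite{Ba}. For compressible polyconvex materials, large data are known to have global measure valued solutions \cite{DST}. For \eqref{eq:el} we know of no earlier example of nonuniqueness or of energy dissipation, and of no global existence theorem for general large data.

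Our first result shows that uniqueness and energy conservation both fail, near every smooth solution. Throughout the paper
\[
\alpha=1/4000 ,
\]
and a solution is {\em of class $C^{1,\alpha}$} if $\pr_tX$, $\nabla X$ and $P$ belong to $C^\alpha_{t,y}$.

\begin{thm}[Weak Solutions with Prescribed Energy]\label{thm:main}
Let $d\in\{2,3\}$ and let $\bar X$ be a smooth solution of \eqref{eq:el} on $[0,T]$. Let $J\subseteq[0,T]$ be a compact interval, let $e\in C^1(J)$ be positive, and let $\epsilon>0$. For all sufficiently small $\delta>0$ there is a weak solution $X$ of class $C^{1,\alpha}$ on $[0,T]$ such that
\begin{enumerate}
\item $\|X-\bar X\|_{C^1}<\epsilon$, and $X(t)=\bar X(t)$ whenever $\dist(t,J)\ge\epsilon$;
\item $\EE[X](t)=\EE[\bar X]+\delta e(t)$ for all $t\in J$.
\end{enumerate}
\end{thm}

With $\bar X=y$ this gives a solid that is at rest, moves for a while with no applied force, and returns to rest. With $J=[0,T]$ and $e$ strictly decreasing, it gives solutions that dissipate energy and contain no shocks.

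In three dimensions the reference motion need not be a solution, or close to one.

\begin{thm}[$h$-principle]\label{thm:h}
Let $d=3$ and let $\bar X$ be a smooth motion on $[0,T]$ with constant momentum. Let $J\subseteq[0,T]$ be a compact interval such that $\bar X$ solves \eqref{eq:el} on $[0,T]\setminus J$; the choice $J=[0,T]$ is always allowed. For every $\epsilon>0$ there is a weak solution $X$ of class $C^{1,\alpha}$ on $[0,T]$ such that $\|X-\bar X\|_{C^0}<\epsilon$, and $X(t)=\bar X(t)$ whenever $\dist(t,J)\geq\epsilon$.
\end{thm}

Conservation of momentum passes to uniform limits. It is therefore the only condition for a smooth motion to be a uniform limit of weak solutions. Theorem~\ref{thm:h} also has the following consequence which, combined with local existence, applies to all smooth initial data.

\begin{cor}[Global Weak Solutions]\label{cor:global}
Let $d=3$ and let $X_*$ be a smooth solution of \eqref{eq:el} on $[-\tau,\tau]$. There are infinitely many weak solutions of class $C^{1,\alpha}$ on $\R\times\T^3$ that coincide with $X_*$ for $t$ near $0$.
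\end{cor}

\begin{rem}
The energy of the solutions in Corollary~\ref{cor:global} rises above its initial value. In this respect they resemble the global solutions of \cite{Wi} for the Euler equations and of \cite[Theorem 1.2]{IV} for active scalars. We do not obtain solutions that obey the energy inequality for arbitrary data. The exponent $\alpha$ has not been optimized.
\end{rem}

The proofs use convex integration, in the form introduced by Nash \cite{Na} and brought to the Euler equations by De Lellis and Sz\'ekelyhidi \cite{DS}. Our starting point is the idea of Isett and Vicol \cite{IV}: by incompressibility, a one-dimensional oscillation does not interfere with itself, so that the error can be removed one component at a time by waves of increasing frequency, as for isometric embeddings \cite{Na,CDS}.

Two other lines of work are close to ours. Mao and Qu \cite{MQ1,MQ2} constructed nonunique $C^{1,\alpha}$ solutions of compressible elastic wave systems, where the error is cancelled by a quadratic nonlinearity. For ideal magnetohydrodynamics in three dimensions, Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} constructed H\"older continuous dissipative solutions, and Giardi and Sz\'ekelyhidi \cite{GS1,GS2} raised the exponent to $1/5-$ and then to $1/3-$. From \cite{EPP} we take the device of perturbing by volume preserving diffeomorphisms, and from \cite{GS1} that of generating them as time-one flows. The waves of those papers have wave vectors orthogonal to the magnetic field. In \eqref{eq:eul} the columns of $F$ act as $d$ magnetic fields that span $\R^d$, so no such wave vector exists.

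\subsection{Difficulties and new ideas}

For \eqref{eq:el}, the cancellation of \cite{IV} is complete. A single wave has no self-interference, but it also has no low frequency output, much as for the odd multipliers that are excluded in \cite{IV}. The schemes mentioned above thus have no quadratic term to work with.

Our main observation is that two crossing shear waves of amplitude $s$ exert a mean stress of size $s^4$. When they meet at an angle of $60^\circ$, this stress has rank one. To use it, all oscillating errors have to be removed up to order $s^5$, including resonant ones. We do this in the Cell Lemma of Section~\ref{sec:cell} by an expansion of Stokes type, in which each wave shifts the frequency of the other. Such shifts are classical for water waves \cite{LP,Wh}.

The absence of self-interference then becomes an advantage. A single wave of arbitrarily large amplitude can be added with an arbitrarily small error. We use such waves to adjust the energy. We also use them to prestrain the material, after which a large error is small compared to the elastic stress. This is how Theorem~\ref{thm:h} is reduced to a perturbative statement.

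\subsection{Outline of the Paper}

Section~\ref{sec:outline} describes the construction informally. The Main Lemma is stated in Section~\ref{sec:main} and proved in Sections~\ref{sec:cell}--\ref{sec:stress}. Section~\ref{sec:single} treats single waves. Theorem~\ref{thm:main} is proved in Section~\ref{sec:pf1}, and Theorem~\ref{thm:h} and Corollary~\ref{cor:global} in Section~\ref{sec:pf2}. Section~\ref{sec:end} lists some open questions.

\subsection{Notation}

We write $z=(t,x)$. The operator $D$ is the space-time gradient, while $\nabla$ and $\dv$ are spatial, with $(\nabla Z)^{ij}=\pr_{x_j}Z^i$ and $(\dv E)^i=\pr_{x_j}E^{ij}$. Repeated indices are summed, and $b,c$ range over $\{1,2\}$. The norm $\|\cdot\|$ is the supremum norm, and $|F|$ is the operator norm of a matrix. Compositions and inverses of motions are taken at fixed time. For a smooth motion $\Th$ we have the Piola identity
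\begin{equation}\label{eq:piola}
(\dv E)\circ\Th=\dv\big((E\circ\Th)\cof\nabla\Th\big),\qquad \cof\nabla\Th=\nabla\Th^{-T}.
\end{equation}

\section{Basic Technical Outline}\label{sec:outline}

This section is motivation only and is not used in the proofs. We work with motions that solve \eqref{eq:eul} up to an error $\dv R$. The aim is to cancel $R$ by adding a displacement $\la^{-1}Y(\la\phi)$ with $\la$ large.

\subsection{The Stress Term}

Consider a plane wave $X=Ay+Y(\xi\cdot y-\omega t)$ with $\det A=1$, and let $k=A^{-T}\xi$. Then \eqref{eq:el} becomes
\[
(\omega^2-|\xi|^2)Y''+P'k=0,\qquad k\cdot Y'=0 .
\]
Hence $P$ is constant, and the only nonlinear term $P\cof\nabla X$ has the same average as it has without the wave.

Now superpose two waves $sf(\theta_1)$ and $sg(\theta_2)$ with different directions. The determinant acquires a term $-s^2f'g'$. Restoring incompressibility takes a displacement of size $s^2$, which does not solve the wave equation and must be driven by a pressure of size $s^2$. The product of these two terms has a nonzero average of size $s^4$.

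\subsection{The Resonant Interference Terms}

Errors that depend on both phases can be removed by small corrections. Errors that depend on one phase are resonant. At order $s^2$ there are none, by the cancellation of \cite{IV}. At order $s^3$ they are first harmonics, and we remove them by shifting the two frequencies by $O(s^2)$. At order $s^4$ they are even harmonics. These can be corrected because each wave makes the medium dispersive for the other, so that the higher harmonics are slightly out of resonance.

\subsection{Overlapping Waves}

We localize to small cubes and treat overlapping cubes one after another. Each pair of waves therefore sees a deformation gradient that the earlier pairs have changed by $O(s)$ on a very fine scale. This would change the required frequency shift by $O(s^3)$ and leave an error $O(s^4)$, as large as the one being removed. To avoid this, we prescribe the frequency shift in advance and let the amplitudes adapt to it pointwise. The mean stress then changes only by $O(s^5)$.

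\section{The Main Lemma}\label{sec:main}

A {\em pair} $(u,F)$ consists of a smooth vector field and a smooth matrix field on $\R\times\T^d$ such that $u$ and the columns $F_j$ of $F$ are divergence free. We do not require $\det F=1$. This allows a rescaling of time in Section~\ref{sec:pf2}, which also produces a damping term. So we fix a smooth function $\mu(t)$, equal to zero except in Section~\ref{sec:pf2}, and set
\[
\MM(u,F)=\pr_tu+\mu u+\dv(u\otimes u-FF^T).
\]
If $\mu=0$ and $(u,F)$ is the Eulerian pair of a motion $X$, then $\MM(u,F)\circ X=\pr_t^2X-\Delta X$.

The {\em push-forward} of $(u,F)$ by a smooth motion $\Th(t,x)$ is the pair $(u',F')$ given by
\begin{equation}\label{eq:push}
u'\circ\Th=\pr_t\Th+\nabla\Th\,u,\qquad F'\circ\Th=\nabla\Th\,F .
\end{equation}
If $(u,F)$ belongs to $X$, then $(u',F')$ belongs to $\Th\circ X$. By the chain rule,
\begin{equation}\label{eq:box}
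\MM(u',F')\circ\Th=\Box\Th,\qquad
\Box:=(\pr_t+u\cdot\nabla)^2+\mu(\pr_t+u\cdot\nabla)-\sum_j(F_j\cdot\nabla)^2 .
\end{equation}
In particular $\Box x=\MM(u,F)$.

\begin{defn}\label{def:level}
Fix an interval $I_0$. A {\bf stress field} $(u,F,p,R)$ consists of a pair, a smooth function $p$, and a smooth matrix field $R$ with compact support in time, not necessarily symmetric, such that
\begin{equation}\label{eq:sf}
\MM(u,F)+\nabla p=\dv R\qquad\text{for }t\in I_0 .
\end{equation}
It has {\bf size} $M$ if $|u|+|F|+|p|\le M$ and $|F|\ge1/M$ everywhere. It has {\bf frequency} $\Xi$ if
\[
\|D^m(u,F)\|+\|\mu^{(m-1)}\|\le\Xi^m\quad(m=1,2),\qquad \|Dp\|+\|DR\|\le\Xi .
\]
It has {\bf level} $a\in(0,1)$ if it has frequency $a^{-3000}$ and $\|R\|\le a^{9/2}$.
\end{defn}

\begin{lem}[The Main Lemma]\label{lem:main}
For each $M\geq1$ there are $a_*>0$ and $C$, depending only on $M$, with the following property. Let $(u,F,p,R)$ be a stress field of size $M$ and level $a\le a_*$, and put $\Xi=a^{-3000}$. Then there are a smooth motion $\Th$ and a stress field $(u',F',p',R')$ of frequency $a^{-250}\Xi$, with $(u',F')$ given by \eqref{eq:push}, such that
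\begin{gather}
\|R'\|\le Ca^5,\qquad \|\Th-x\|\le a/\Xi,\qquad \|u'-u\|+\|F'-F\|+\|p'-p\|\le Ca,\label{eq:ml1}\\
\Big|\int_{\T^d}\Big(|u'|^2+\sum_j|F_j'|^2-|u|^2-\sum_j|F_j|^2\Big)dx\Big|\le Ca^2\quad\text{for all }t.\label{eq:ml2}
\end{gather}
At times whose distance from the time support of $R$ exceeds $1/\Xi$, we have $\Th=x$, $p'=p$ and $R'=0$.
\end{lem}

It is essential for Theorem~\ref{thm:h} that the constants depend on a lower bound for the largest singular value of $F$ only.

\section{The Cell Lemma}\label{sec:cell}

Let $k=(k_1,k_2)$ be linearly independent vectors in $\R^d$, and let $A_1,A_2$ be the dual basis of the plane they span, so that $A_b\cdot k_c=\delta_{bc}$. We call $k$ {\em standard} if $|k_1|=|k_2|=1$ and $k_1\cdot k_2=1/2$. Its {\em axis} is then the unit vector $n=(k_1+k_2)/\sqrt3$.

In this section and the next, $\pr_b=\pr/\pr\theta_b$ acts on functions of $\theta\in\T^2$. We write $\av\cdot$ for the average in $\theta$, and $\av\cdot_b$ for the average in $\theta_b$ alone. The operators $\nabla_k$, $\dv_k$, $\Delta_k$ are obtained by replacing $\nabla$ with $k_b\pr_b$; thus $\nabla_kY=\pr_bY\otimes k_b$. For any $Y(\theta)$ with values in the plane of $k$, the usual null Lagrangian identities give
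\begin{equation}\label{eq:null}
\dv_k\cof(I+\nabla_kY)=0,\qquad\av{\cof(I+\nabla_kY)}=I .
\end{equation}
Given $H(\theta)$, let $\theta+y^\sigma(\theta)$ be the time $\sigma$ flow of the field $(\pr_2H,-\pr_1H)$, and put $Y^\sigma[H]=y^\sigma_bA_b$. Since this flow preserves area,
\begin{equation}\label{eq:ham}
\det(I+\nabla_kY^\sigma[H])=1,\qquad \av{Y^\sigma[H]}=0 .
\end{equation}
Finally, let
\[
L_s=2\pr_1\pr_2+s^2(\pr_1^2+\pr_2^2).
\]

\begin{lem}[Cell Lemma]\label{lem:cell}
For $k$ in a neighborhood of the set of standard pairs and $|s|\le1$, there are smooth functions $H(k,s,\theta)=O(s)$ and $\varpi(k,s,\theta)=O(s^2)$, and a smooth matrix function $\Sigma(k)$, such that $Y=Y^1[H]$ satisfies
\begin{align}
L_sY+\dv_k\big(\varpi\cof(I+\nabla_kY)\big)&=O(s^5),\label{eq:cell1}\\
\av{\varpi\cof(I+\nabla_kY)}&=s^4\Sigma(k)+O(s^5).\label{eq:cell2}
\end{align}
Here $O(s^m)$ denotes $s^m$ times a smooth function of $(k,s,\theta)$. If $k$ is standard with axis $n$, then
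\begin{equation}\label{eq:Sigma}
\Sigma(k)=\tfrac83\,n\otimes n .
\end{equation}
\end{lem}

\begin{proof}
We first find mean zero trigonometric polynomials $Y=\sum_{m=1}^4s^mY_m$ and $\varpi=\sum_{m=2}^4s^m\varpi_m$, with $Y$ valued in the plane of $k$, that satisfy \eqref{eq:cell1} and $\det(I+\nabla_kY)=1+O(s^5)$. These conditions involve only that plane. In Steps 1--4 we therefore work with $2\times2$ matrices, for which $\cof B=(\operatorname{tr}B)I-B^T$ is linear. The equations at order $s^m$ are
\begin{equation}\label{eq:order}
2\pr_1\pr_2Y_m+\nabla_k\varpi_m=\mathbf f_m,\qquad \dv_kY_m=\mathbf g_m,
\end{equation}
where $\varpi_1=0$, terms with nonpositive index vanish, and
\[
\mathbf f_m=-(\pr_1^2+\pr_2^2)Y_{m-2}-\sum_{i+i'=m}\cof(\nabla_kY_i)\nabla_k\varpi_{i'},\qquad
\mathbf g_m=-\frac12\sum_{i+i'=m}\cof(\nabla_kY_i):\nabla_kY_{i'} .
\]
Both right hand sides are divergences and have mean zero.

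{\bf Step 1: The linear problem.} On a Fourier mode $e^{i(j\theta_1+l\theta_2)}$ with $jl\ne0$, the system \eqref{eq:order} is uniquely solvable. On a mode with $l=0\neq j$, it is solvable exactly when $\mathbf f_m$ is parallel to $k_1$, that is, orthogonal to $A_2$. We then select the solution with $Y_m$ parallel to $k_1$. The case $j=0\ne l$ is symmetric. So \eqref{eq:order} is solvable if and only if
\begin{equation}\label{eq:solv}
\av{A_2\cdot\mathbf f_m}_2=0,\qquad\av{A_1\cdot\mathbf f_m}_1=0,
\end{equation}
and the selected solution depends linearly on the data. We may add to $Y_m$ any field
\[
N[f,g]=f(\theta_1)A_2+g(\theta_2)A_1 .
\]
Since $\nabla_kN[f,g]=f'A_2\otimes k_1+g'A_1\otimes k_2$, we have
\begin{equation}\label{eq:N}
\det\nabla_kN[f,g]=-f'g',\qquad A_2\cdot\cof(\nabla_kN[f,g])\nabla_k\varpi=-g'\pr_1\varpi .
\end{equation}
The first identity contains no term in $f'^2$ or $g'^2$. This is the vanishing of self-interference.

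{\bf Step 2: Orders one and two.} Take $Y_1=N[f_1,g_1]$ with $f_1=\beta_1\sin\theta_1$ and $g_1=\beta_2\sin\theta_2$, where $\beta_1,\beta_2>0$ are to be chosen. Then $\mathbf f_2=0$ and $\mathbf g_2=f_1'g_1'$. Define
\[
\Pi[f,g]=-2\pr_1\pr_2\Delta_k^{-1}(f'g').
\]
With $k_\pm=k_1\pm k_2$, the equations at order two are solved by $\varpi_2=\Pi[f_1,g_1]$ and
\begin{equation}\label{eq:Y2}
Y_2=\frac{\beta_1\beta_2}2\sum_\pm\frac{k_\pm}{|k_\pm|^2}\sin(\theta_1\pm\theta_2)+N[f_2,g_2].
\end{equation}
The functions $f_2,g_2$ will be combinations of the harmonics $\pm2,\pm4$.

{\bf Step 3: Order three.} If $f'=e^{ij\theta_1}$, then
\[
\Pi[f,g_1]=-\beta_2\sum_\pm\frac{\pm j}{|jk_1\pm k_2|^2}\,e^{i(j\theta_1\pm\theta_2)} .
\]
Consequently
\begin{equation}\label{eq:Gamma}
\av{g_1'\,\Pi[f,g_1]}_2=\beta_2^2\,\Gamma_1(j)f',\qquad
\Gamma_1(j)=\frac{2j^2\,k_1\cdot k_2}{|jk_1+k_2|^2\,|jk_1-k_2|^2}.
\end{equation}
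Define $\Gamma_2$ by exchanging $k_1$ and $k_2$. For a standard pair, $|A_b|^2=4/3$ and
\begin{equation}\label{eq:disp}
\Gamma_b(\pm1)=\tfrac13,\qquad\Gamma_b(\pm2)=\tfrac4{21},\qquad\Gamma_b(\pm4)=\tfrac{16}{273}.
\end{equation}
By \eqref{eq:N} and \eqref{eq:Gamma},
\[
\av{A_2\cdot\mathbf f_3}_2=-|A_2|^2f_1''+\pr_1\av{g_1'\varpi_2}_2=\big(\beta_2^2\Gamma_1(1)-|A_2|^2\big)f_1'' .
\]
Thus \eqref{eq:solv} holds for $m=3$ if we choose
\[
\beta_2^2=|A_2|^2/\Gamma_1(1),\qquad \beta_1^2=|A_1|^2/\Gamma_2(1).
\]
These are smooth and positive near the standard pairs, where they equal $4$. Let $(Y_3,\varpi_3)$ be the selected solution.

{\bf Step 4: Order four.} Suppose first that $f_2=g_2=0$. Then every term of order $m$ contains only modes with $|j|+|l|\le m$ and $j+l\equiv m \pmod 2$. Hence $\av{A_2\cdot\mathbf f_4}_2$, which has mean zero, contains only the harmonics $\pm2,\pm4$ of $\theta_1$.

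Now restore $f_2$ and $g_2$. This leaves $\mathbf f_3$ unchanged and adds $f_1'g_2'+f_2'g_1'$ to $\mathbf g_3$. It therefore adds $\Pi[f_1,g_2]+\Pi[f_2,g_1]$ to $\varpi_3$. By \eqref{eq:N}, it adds to $\av{A_2\cdot\mathbf f_4}_2$ the quantity
\[
-|A_2|^2f_2''+\pr_1\av{g_1'\Pi[f_2,g_1]}_2+\pr_1\av{g_1'\Pi[f_1,g_2]+g_2'\Pi[f_1,g_1]}_2 .
\]
The last term vanishes, since $g_1$ and $g_2$ have no harmonic in common. The first two multiply the harmonic $j$ of $f_2''$ by $\beta_2^2(\Gamma_1(j)-\Gamma_1(1))$. By \eqref{eq:disp}, this factor is nonzero for $j=\pm2,\pm4$ near the standard pairs. So there is a unique real $f_2$, smooth in $k$, for which the first condition in \eqref{eq:solv} holds with $m=4$. The second condition determines $g_2$ in the same way. We then solve for $(Y_4,\varpi_4)$.

{\bf Step 5: The mean stress.} Put $B=I+\nabla_kY$, now as a $d\times d$ matrix. Take the tensor product of \eqref{eq:cell1} with $Y$, average, and integrate by parts. Since $(\cof B)(\nabla_kY)^T=(\det B)I-\cof B$ and $\av\varpi=0$, we obtain
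\[
\av{\varpi\cof B}=-\av{L_sY\otimes Y}+O(s^6).
\]
The fields $N[f,g]$ are annihilated by the symmetric operator $\pr_1\pr_2$, so they do not contribute to $\av{\pr_1\pr_2Y\otimes Y}$. By \eqref{eq:Y2}, we get \eqref{eq:cell2} with
\[
\Sigma=\frac{\beta_1^2\beta_2^2}4\Big(\frac{k_+\otimes k_+}{|k_+|^4}-\frac{k_-\otimes k_-}{|k_-|^4}\Big)+\frac{\beta_1^2}2A_2\otimes A_2+\frac{\beta_2^2}2A_1\otimes A_1 .
\]
For a standard pair, $k_+=\sqrt3\,n$, the vector $k_-$ is a unit vector orthogonal to $n$, and $A_{1,2}=n/\sqrt3\pm k_-$. Hence
\[
\Sigma=\big(\tfrac43n\otimes n-4k_-\otimes k_-\big)+\big(\tfrac43n\otimes n+4k_-\otimes k_-\big)=\tfrac83n\otimes n .
\]

{\bf Step 6: The Hamiltonian.} It remains to find $H$ with $Y^1[H]=Y+O(s^5)$. Start from $H=0$, and suppose that $Y^1[H]=Y+s^mU+O(s^{m+1})$ for some $1\le m\le4$. Comparing determinants and averages with \eqref{eq:ham} gives $\dv_kU=0$ and $\av U=0$. So $U=\pr_2H_m\,A_1-\pr_1H_m\,A_2$ for a unique mean zero $H_m$. Replacing $H$ by $H-s^mH_m$ raises $m$ by one. After four steps we have the required $H$. Replacing $Y$ by $Y^1[H]$ does not affect \eqref{eq:cell1} or \eqref{eq:cell2}.
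\end{proof}

\section{The Construction}\label{sec:constr}

We now assume the hypotheses of Lemma~\ref{lem:main}. In this section and the next, constants depend only on $M$ and on the number of derivatives taken, and $a$ is small depending on $M$.

For a function $f(z)$, or a {\em profile} $f(z,\theta)$, we write $f=O_\La(\beta)$ if
\[
|D^m\pr_\theta^{m'}f|\le C_{m,m'}\,\beta\La^m\qquad\text{for all }m,m'\ge0 .
\]

\subsection{Regularizing and decomposing the stress}

Let $R_\ell$ and $p_\ell$ be space-time mollifications of $R$ and $p$ at scale $\ell=a^5/\Xi$. Then
\begin{equation}\label{eq:moll}
\|R-R_\ell\|+\|p-p_\ell\|\le Ca^5,\qquad R_\ell=O_{1/\ell}(a^{9/2}),\qquad p_\ell=O_{1/\ell}(1).
\end{equation}
We symmetrize the stress as in \cite{DS}, by setting
\[
S=\nabla b+(\nabla b)^T-(\dv b)I,\qquad b=\Delta^{-1}\dv R_\ell .
\]
Then $\dv S=\dv R_\ell$. The map $R_\ell\mapsto S$ is a spatial Fourier multiplier whose symbol is smooth and homogeneous of degree zero. By \eqref{eq:moll}, the Littlewood--Paley piece of $S$ at frequency $2^j$ is bounded by $Ca^{9/2}\min(1,2^{-j}/\ell)$. The same holds for $\ell DS$. Summing in $j$ and recalling that $\ell$ is a power of $a$, we get
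\begin{equation}\label{eq:S}
\|S\|+\ell\|DS\|\le Ca^{9/2}\log(1/\ell)\le a^{17/4}.
\end{equation}

Choose $r\in[a\ell/2,a\ell]$ so that $2\pi/r$ is an even integer. Let $Q$ range over the open space-time cubes of side $2r$ with centers $z_Q\in r\Z^{1+d}$. Take a partition of unity $\sum_Q\chi_Q^4=1$ formed by products of translates of one bump function, with $\chi_Q\in C_c^\infty(Q)$ and $\chi_Q=O_{1/r}(1)$. The parity of $z_Q/r$ divides the cubes into $2^{d+1}$ classes of pairwise disjoint cubes.

A cube is {\em active} if its time interval meets the time support of $R_\ell$. From now on, only active cubes are considered. The sum of their $\chi_Q^4$ depends only on $t$, and it equals $1$ on $\supp S$.

Fix $Q$ and write $u_Q,F_Q,S_Q$ for values at $z_Q$. Choose unit vectors $v,v'$ with $F_Qv'=|F_Q|v$. Choose an orthonormal basis $\nu_1,\dots,\nu_d$ with $\nu_i\cdot v=d^{-1/2}$, and put $N_{Q,i}=(a^4I+S_Q)^{1/2}\nu_i$. Then
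\begin{equation}\label{eq:decomp}
\sum_{i=1}^dN_{Q,i}\otimes N_{Q,i}=a^4I+S_Q,\qquad |a^{-2}N_{Q,i}-\nu_i|\le Ca^{1/4}.
\end{equation}

\subsection{The phase functions}

Fix $Q$ and $i$. Since $d\le3$ and $\arccos(1/\sqrt3)<55^\circ$, the direction $n$ of $N_{Q,i}$ makes an angle of at most $56^\circ$ with $v$. Let $k^0=(k_1^0,k_2^0)$ be a standard pair with axis $n$. Its vectors make an angle of $30^\circ$ with $n$, so $v\cdot k_b^0\ge\cos86^\circ>1/15$.

For space-time covectors $\eta=(\omega,\xi)$ and $\eta'=(\omega',\xi')$ define
\[
q(\eta,\eta')=(\omega+u_Q\cdot\xi)(\omega'+u_Q\cdot\xi')-F_Q^T\xi\cdot F_Q^T\xi' .
\]
The operator $\Box_Q=q(D,D)$ is $\Box$ with frozen coefficients and without damping. Let $\eta_b=(\omega_b,k_b^0)$ be the null covectors determined by
\[
\omega_1+u_Q\cdot k_1^0=|F_Q^Tk_1^0|,\qquad \omega_2+u_Q\cdot k_2^0=-|F_Q^Tk_2^0| .
\]
We have $F_Q^Tk_b^0\cdot v'=|F_Q|\,v\cdot k_b^0\ge1/(15M)$. For any two vectors, $|\xi||\xi'|+\xi\cdot\xi'\ge2(\xi\cdot v')(\xi'\cdot v')$, as one sees by reflecting $\xi'$ in the line through $v'$. Therefore
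\begin{equation}\label{eq:q0}
q_0:=q(\eta_1,\eta_2)\le-2/(15M)^2 .
\end{equation}
Define the amplitude $s=s_0\chi_Q=O_{1/r}(a)$, where the constant $s_0>0$ is given by
\begin{equation}\label{eq:s0}
\tfrac83\,q_0\,s_0^4\;n\otimes n=-N_{Q,i}\otimes N_{Q,i}.
\end{equation}

Lift $Q$ to $\R^{1+d}$, and let $\varphi_b$ solve
\[
2q(\eta_b,D\varphi_b)=q_0s^2\quad\text{(no sum)},\qquad\varphi_b=0\text{ at the central time of }Q .
\]
This is a transport equation with bounded constant coefficients, and the coefficient of $\pr_t$ has modulus at least $2/(15M)$. Hence $D\varphi_b=O_{1/r}(a^2)$ on $Q$. Our phases are
\[
\phi_b=\eta_b\cdot z+\varphi_b .
\]
With $q^{bc}=q(D\phi_b,D\phi_c)$, we have on $Q$
\begin{equation}\label{eq:qbc}
q^{12}=q_0+O_{1/r}(a^2),\qquad q^{11},\,q^{22}=q^{12}s^2+O_{1/r}(a^4).
\end{equation}

\subsection{The shape of the corrections}

The next proposition removes one term of \eqref{eq:decomp}. The motion $\Th$ and the function $\pi$ in its statement record the corrections that have already been made.

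\begin{prop}\label{prop:wave}
Let $\La\ge1/r$ and $\la=a^{-5}\La$. Let $\Th$ be a smooth motion with $D(\Th-x)=O_\La(a)$, and let $\pi=O_\La(1)$. For each $Q$ and $i$ there are a smooth motion $\Th'=\Th+Z$, a function $\pi'$, and matrix fields $W,E$ with $Z=\dv W$, such that
\begin{equation}\label{eq:wave}
\Box_QZ+\dv\big(\pi'\cof\nabla\Th'-\pi\cof\nabla\Th\big)=\dv\big(-\chi_Q^4\,N_{Q,i}\otimes N_{Q,i}+E\big).
\end{equation}
The fields $W$, $\pi'-\pi$ and $E$ are supported in $\supp\chi_Q$, and
\begin{equation}\label{eq:wavebd}
W=O_\la(a\la^{-2}),\qquad\pi'-\pi=O_\la(a^2),\qquad E=O_\la(a^5).
\end{equation}
Moreover $\Th'=\Th\circ\Phi$, where $\Phi$ is a motion equal to the identity outside $\supp\chi_Q$.
\end{prop}

\begin{proof}
For a profile $f$ put $f^\sharp(z)=f(z,\la\phi(z))$, where $\phi=(\phi_1,\phi_2)$. Then
\[
D(f^\sharp)=(Df+\la\,\pr_bf\,D\phi_b)^\sharp ,
\]
and $f=O_\La(\beta)$ implies $f^\sharp=O_\la(\beta)$.

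Set $k_b=\nabla\Th^{-T}\nabla\phi_b=k_b^0+O_\La(a)$. Let $A_b$ be the dual basis, and let $\tilde A_b=\nabla\Th^{-1}A_b$, so that $\tilde A_b\cdot\nabla\phi_c=\delta_{bc}$. Evaluating the functions of Lemma~\ref{lem:cell} at $(k(z),s(z))$ gives profiles $H,Y=O_\La(a)$ and $\varpi=O_\La(a^2)$, which vanish outside $\supp\chi_Q$.

{\bf Step 1: The diffeomorphism.} Define
\[
G=\la^{-2}H^\sharp\,(\tilde A_1\otimes\tilde A_2-\tilde A_2\otimes\tilde A_1),\qquad V=\dv G .
\]
Since $G$ is skew, $V$ is divergence free. Also $V=\la^{-1}\mathcal V^\sharp$, where
\[
\mathcal V=\pr_2H\,\tilde A_1-\pr_1H\,\tilde A_2+O_\La(a^6).
\]
For each $t$ let $\Phi^\sigma$, $0\le\sigma\le1$, be the flow of $V(t,\cdot)$. Put $\Th^\sigma=\Th\circ\Phi^\sigma$, and
\[
\Th'=\Th^1,\qquad\pi'=\pi+q^{12}\varpi^\sharp .
\]
The flow is autonomous in $\sigma$ and $G$ is skew, so $\pr_\sigma\Th^\sigma=\nabla\Th^\sigma\,V=\dv(\nabla\Th^\sigma G)$. Thus
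\begin{equation}\label{eq:W}
Z=\dv W,\qquad W=\int_0^1\nabla\Th^\sigma\,G\,d\sigma .
\end{equation}

{\bf Step 2: Two-scale expansion.} Consider the system in $(x,\theta)$, with $t$ as a parameter,
\[
\frac{dx}{d\sigma}=\la^{-1}\mathcal V,\qquad\frac{d\theta_b}{d\sigma}=\mathcal V\cdot\nabla\phi_b .
\]
It preserves $\theta-\la\phi$, and on the graph $\theta=\la\phi$ it reduces to the flow $\Phi^\sigma$. In the variables $(\La z,\theta)$, its right hand side differs from $(0,\pr_2H,-\pr_1H)$ by a field all of whose derivatives are $O(a^6)$. By Gr\"onwall's inequality for the equation and its derivatives, its flow has the form
\[
\big(x+\la^{-1}\xi^\sigma,\ \theta+y^\sigma+O_\La(a^6)\big),
\]
where $y^\sigma$ is as in Section~\ref{sec:cell} and $\xi^\sigma$ is the integral of $\mathcal V$ along the trajectory. Since $\La\la^{-1}\xi^\sigma=O_\La(a^6)$, the coefficients $\tilde A_b$ may be frozen in this integral, and $\xi^\sigma=y_b^\sigma\tilde A_b+O_\La(a^6)$. Taylor's formula for $\Th$ now gives
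\begin{equation}\label{eq:Zs}
\Th^\sigma=\Th+\la^{-1}(\mathcal Z^\sigma)^\sharp,\qquad \mathcal Z^\sigma=Y^\sigma[H]+O_\La(a^6).
\end{equation}
By \eqref{eq:W}, it follows that $W=\la^{-2}\mathcal W^\sharp$ with $\mathcal W=O_\La(a)$.

Let $\mathsf d_l=(\pr_{x_l}\phi_b)\pr_b$. The identity $Z=\dv W$ says that $(\mathcal Z^1)^i=\mathsf d_l\mathcal W^{il}+\la^{-1}\pr_{x_l}\mathcal W^{il}$ on the graph $\theta=\la\phi$. Adding a constant vector to $\la\phi$ does not change any of the profiles, so this identity holds for all $(z,\theta)$. Hence
\begin{equation}\label{eq:dW}
\mathsf d_l\mathcal W^{il}=Y^i+O_\La(a^6).
\end{equation}

{\bf Step 3: The flux.} As $\Box_Q$ has constant coefficients, the left side of \eqref{eq:wave} is the divergence of
\[
\Box_QW+\pi'\cof\nabla\Th'-\pi\cof\nabla\Th .
\]
This matrix equals $\mathcal F^\sharp$ for a profile $\mathcal F=O_\La(1)$ that vanishes outside $\supp\chi_Q$. By \eqref{eq:Zs}, the profile of $\nabla\Th'$ is $(I+\nabla_kY)\nabla\Th+O_\La(a^6)$. Since $\cof$ is multiplicative,
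\[
\mathcal F=q^{bc}\pr_b\pr_c\mathcal W+\Big[(\pi+q^{12}\varpi)\cof(I+\nabla_kY)-\pi I\Big]\cof\nabla\Th+O_\La(a^5).
\]
We take the average using \eqref{eq:null} and \eqref{eq:cell2}. The factors $q^{12}$, $\Sigma(k)$ and $\cof\nabla\Th$ differ from $q_0$, $\Sigma(k^0)$ and $I$ by $O_\La(a)$. So \eqref{eq:Sigma} and \eqref{eq:s0} give
\begin{equation}\label{eq:avF}
\av{\mathcal F}=q^{12}s^4\,\Sigma(k)\cof\nabla\Th+O_\La(a^5)=-\chi_Q^4\,N_{Q,i}\otimes N_{Q,i}+O_\La(a^5).
\end{equation}
Next we take the divergence in the fast variables. Note that $(\cof\nabla\Th)\nabla\phi_b=k_b$. By \eqref{eq:dW}, \eqref{eq:null}, \eqref{eq:qbc} and \eqref{eq:cell1},
\begin{equation}\label{eq:divF}
\mathsf d_l\mathcal F^{il}=q^{12}\Big[L_sY+\dv_k\big(\varpi\cof(I+\nabla_kY)\big)\Big]^i+O_\La(a^5)=O_\La(a^5).
\end{equation}

{\bf Step 4: Removing the oscillating part.} We use a skew flux corrector, as in periodic homogenization. For each $z\in Q$, the operator $\mathsf L=\mathsf d_l\mathsf d_l$ on $\T^2$ has constant coefficients and is elliptic, uniformly in $z$. Its inverse on mean zero profiles preserves the classes $O_\La(\beta)$, as one sees from Fourier series. Put
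\[
B=\mathsf L^{-1}(\mathcal F-\av{\mathcal F}),\qquad\Psi^{ijl}=\mathsf d_lB^{ij}-\mathsf d_jB^{il}=O_\La(1).
\]
Then
\[
\mathcal F^{ij}-\av{\mathcal F^{ij}}=\mathsf d_l\Psi^{ijl}+\mathsf d_j\mathsf L^{-1}\mathsf d_l\mathcal F^{il},
\]
and the last term is $O_\La(a^5)$ by \eqref{eq:divF}. Furthermore,
\[
(\mathsf d_l\Psi^{ijl})^\sharp=\la^{-1}\pr_{x_l}\big[(\Psi^{ijl})^\sharp\big]-\la^{-1}(\pr_{x_l}\Psi^{ijl})^\sharp .
\]
The first term on the right is divergence free, because $\Psi^{ijl}$ is skew in $j,l$. The second is $O_\la(a^5)$. Together with \eqref{eq:avF}, this proves \eqref{eq:wave} and \eqref{eq:wavebd}. None of these operations enlarges the support in $z$.
\end{proof}

\subsection{The serial iteration}

Start from $\Th_0=x$, $\pi_0=p_\ell$ and $\La_0=1/r$. At each step, choose one class of disjoint cubes and one index $i$, and apply Proposition~\ref{prop:wave} in all cubes of the class at once. By \eqref{eq:wavebd}, its hypotheses hold again, with $\La$ replaced by $a^{-5}\La$ and with larger constants. There are $d\,2^{d+1}\le48$ steps, so all constants still depend only on $M$, and all frequencies are at most
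\[
\La_*:=a^{-240}/r\le2a^{-246}\Xi .
\]
Let $\Th$ and $\pi$ be the final motion and pressure. Then $\Th-x=\sum_{Q,i}Z_{Q,i}$ with $Z_{Q,i}=\dv W_{Q,i}$, and a bounded number of terms is nonzero at each point. We have $D(\Th-x)=O_{\La_*}(a)$ and $\pi-p_\ell=O_{\La_*}(a^2)$. Since every $\la$ is at least $a^{-5}/r$,
\begin{equation}\label{eq:ZW}
\|Z_{Q,i}\|+\|DW_{Q,i}\|\le Ca^6r,\qquad\|DZ_{Q,i}\|+\|D^2W_{Q,i}\|\le Ca .
\end{equation}
We sum \eqref{eq:wave} over all steps and use \eqref{eq:decomp}. The matrix $a^4\sum_Q\chi_Q^4\,I$ depends only on $t$ and has no divergence. We obtain
\begin{equation}\label{eq:sum}
\sum_{Q,i}\Box_QZ_{Q,i}+\dv\big(\pi\cof\nabla\Th-p_\ell I\big)=\dv\Big(-\sum_Q\chi_Q^4S_Q+E_1\Big),\qquad E_1=O_{\La_*}(a^5).
\end{equation}

\section{Estimates for the New Stress}\label{sec:stress}

We now finish the proof of Lemma~\ref{lem:main}.

\paragraph{The freezing error.} Let $\mathsf C=u\otimes u-FF^T$. Since $u$ and the $F_j$ are divergence free, for $Z=\dv W$ we have
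\[
\Box Z=\pr_t^2Z+\dv\big[\pr_t(Z\otimes u)+\pr_tZ\otimes u+\nabla Z\,\mathsf C+\mu(\pr_tW+Z\otimes u)\big].
\]
Hence $\sum_{Q,i}(\Box-\Box_Q)Z_{Q,i}=\dv E_2$, where $E_2$ is the sum over $Q,i$ of
\[
Z\otimes\pr_tu+2\,\pr_tZ\otimes(u-u_Q)+\nabla Z\,(\mathsf C-\mathsf C(z_Q))+\mu(\pr_tW+Z\otimes u),
\]
with $Z=Z_{Q,i}$ and $W=W_{Q,i}$. On $Q$ we have $|u-u_Q|+|\mathsf C-\mathsf C(z_Q)|\le Cr\Xi\le Ca^6$. By \eqref{eq:ZW} and Definition~\ref{def:level},
\[
\|E_2\|\le Ca^7,\qquad\|DE_2\|\le C\La_* .
\]
The second bound uses two derivatives of $u$, one of $F$ and one of $\mu$.

\paragraph{The new equation.} We have $\Box\Th=\MM(u,F)+\sum\Box Z_{Q,i}$. Combining this with \eqref{eq:sf}, \eqref{eq:sum} and $\dv R_\ell=\dv S$, we find for $t\in I_0$ that
\[
\Box\Th+\dv\big((p+\pi-p_\ell)\cof\nabla\Th\big)=\dv E_*,
\]
where
\[
E_*=(R-R_\ell)+\sum_Q\chi_Q^4(S-S_Q)+(p-p_\ell)(\cof\nabla\Th-I)+E_1+E_2 .
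\]
By \eqref{eq:S}, $|S-S_Q|\le Cra^{17/4}/\ell\le Ca^5$ on $Q$. With \eqref{eq:moll}, this gives $\|E_*\|\le Ca^5$ and $\|DE_*\|\le C\La_*$. Define $(u',F')$ by \eqref{eq:push}, and let
\[
p'=(p+\pi-p_\ell)\circ\Th^{-1},\qquad R'=(E_*\nabla\Th^T)\circ\Th^{-1}.
\]
By \eqref{eq:box} and \eqref{eq:piola}, $(u',F',p',R')$ is a stress field. All corrections and errors are supported within time $\ell+2r<1/\Xi$ of the support of $R$.

\paragraph{The frequency.} We have $D(\Th^{-1}-x)=O_{\La_*}(a)$. The chain rule gives $\|D^m(u',F')\|\le C\La_*^m$ for $m=1,2$, and $\|Dp'\|+\|DR'\|\le C\La_*$. Only the derivatives of $(u,F,p,R)$ controlled in Definition~\ref{def:level} enter these bounds. For small $a$, the new field therefore has frequency $a^{-250}\Xi$.

\paragraph{The increments.} By \eqref{eq:ZW}, $\|\Th-x\|\le Ca^6r\le a/\Xi$. Hence
\[
\|u'-u\|\le\|u'\circ\Th-u\|+\|u\circ\Th-u\|\le Ca+\Xi\|\Th-x\|\le Ca .
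\]
The same argument applies to $F$ and $p$, which proves \eqref{eq:ml1}.

For \eqref{eq:ml2}, write $\Th-x=Z=\dv W$ and change variables by $\Th$. The terms quadratic in $DZ$ are $O(a^2)$. The linear terms are
\[
2\int_{\T^d}\Big(u\cdot\dv\pr_tW+\nabla Z:(u\otimes u+FF^T)\Big)dx .
\]
After an integration by parts, they are bounded by $C\Xi(\|DW\|+\|Z\|)\le Ca^2$. This completes the proof of Lemma~\ref{lem:main}. \qed

\section{Single Waves of Arbitrary Amplitude}\label{sec:single}

In this section $\mu=0$. Let $h(\theta)$ be either $\sin\theta\,e_2$ or, when $d=3$, $\sin\theta\,e_2-\cos\theta\,e_3$. Subscripts $t$ and $1$ denote derivatives in $t$ and $y_1$.

\begin{lem}\label{lem:single}
Let $X$ be a smooth motion whose Eulerian pair satisfies $|u|+|F|\le M$ and $\|D^m(u,F)\|\le\Xi^m$ for $m=1,2$, where $\Xi\geq1$. Let $K\ge1$, and let $\rho(t)$ be smooth with $\|\rho^{(m)}\|\le K\Xi^m$ for $0\le m\le3$. For an integer $\la\ge\Xi$ put
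\[
\zeta(t,y)=\la^{-1}\rho(t)\,h(\la(y_1-t)),\qquad X'(t,y)=X(t,y+\zeta(t,y)).
\]
Then $X'$ is a motion, with Eulerian pair
\begin{equation}\label{eq:single1}
u'=u+F\,(\zeta_t\circ X^{-1}),\qquad F'=F+F\,(\zeta_1\circ X^{-1})\otimes e_1 .
\end{equation}
We have $\MM(u',F')=\MM(u,F)+\dv E$, where $E=0$ for $t\notin\supp\rho$ and
\begin{equation}\label{eq:single2}
\|E\|\le CK^2\Xi/\la,\qquad\|DE\|\le CK^2\Xi,\qquad\|D^m(u',F')\|\le CK\la^m\quad(m=1,2).
\end{equation}
If $h=\sin\theta\,e_2$, then
\begin{equation}\label{eq:single3}
\Big|\EE[X']-\EE[X]-\frac{\rho^2}2\int_{\T^d}|\pr_{y_2}X|^2dy\Big|\le CK^2\Xi/\la .
\end{equation}
The constant $C$ depends only on $M$.
\end{lem}

\begin{proof}
Since $\det F=1$, the maps $X$ and $X^{-1}$ have derivatives of order $m+1$ bounded by $C\Xi^m$ for $0\le m\le2$. The field $\zeta$ depends only on $(t,y_1)$ and is orthogonal to $e_1$. So $\Phi=y+\zeta$ preserves volume, and $\zeta$ and its derivatives are invariant under $\Phi$. The chain rule gives \eqref{eq:single1}, from which the last bound in \eqref{eq:single2} follows.

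The self-interference terms $\zeta_t\cdot\nabla\zeta_t$ and $\zeta_1\cdot\nabla\zeta_1$ vanish. Therefore
\begin{align*}
\big[\MM(u',F')-\MM(u,F)\big]\circ X={}&(\zeta_{tt}-\zeta_{11})\cdot\nabla X+2\zeta_t\cdot\nabla X_t-2\zeta_1\cdot\nabla X_1\\
&+\dv\big[\nabla X\,(\zeta_t\otimes\zeta_t-\zeta_1\otimes\zeta_1)\big].
\end{align*}
As $\zeta_t+\zeta_1=\la^{-1}\rho'h$, the last bracket is bounded by $CK^2\Xi/\la$.

For the first three terms, note that any field $U(t,y_1)$ orthogonal to $e_1$ satisfies
\[
U_1\cdot\nabla f=\dv\big[(U\cdot\nabla f)\otimes e_1-f_1\otimes U\big].
\]
The mean zero primitive in $y_1$ of $\zeta_{tt}-\zeta_{11}=\la^{-1}\rho''h-2\rho'h'$ is bounded by $CK\Xi/\la$. Those of $\zeta_t$ and $\zeta_1$ are bounded by $CK/\la$. We apply the identity with $f=X,X_t,X_1$. The whole expression becomes $\dv E_L$ with $\|E_L\|\le CK^2\Xi/\la$, and one further derivative costs at most a factor $C\la$. By \eqref{eq:piola} we may take $E=(E_L\nabla X^T)\circ X^{-1}$.

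Finally, changing variables by $\Phi$,
\[
\EE[X']-\EE[X]=\int\Big(X_t\cdot\nabla X\zeta_t+X_1\cdot\nabla X\zeta_1+\tfrac12|\nabla X\zeta_t|^2+\tfrac12|\nabla X\zeta_1|^2\Big)dy .
\]
If $h=\sin\theta\,e_2$, then $\zeta_1=\rho\cos(\la(y_1-t))e_2$ and $\zeta_t=-\zeta_1+O(K\Xi/\la)$. Writing $2\cos^2\theta=1+\cos2\theta$ and integrating the oscillating terms by parts in $y_1$ gives \eqref{eq:single3}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf1}

Take $\mu=0$ and $I_0=[0,T]$. We use the parameters
\begin{equation}\label{eq:param}
a_{j+1}=a_j^{11/10},\qquad\Xi_j=a_j^{-3000},\qquad\text{so that}\quad a_{j+1}^{9/2}=a_j^{4.95},\quad\Xi_{j+1}=a_j^{-300}\Xi_j .
\end{equation}
Constants may depend on $\bar X$ and $e$, but not on $j$ or $\delta$.

\subsection{The Base Case}

Extend the velocity of $\bar X$, as a divergence free field, and its pressure to smooth functions on $\R\times\T^d$ with compact support in time. Extend $\bar X$ by the flow of this velocity. With $R_0=0$, we obtain a stress field $(u_0,F_0,p_0,R_0)$ belonging to $X_0=\bar X$. It has some size $M_0$, since $|F_0|\ge1$. Define $a_0$ by $a_0^{1.9}=\delta\min e$. For small $\delta$, the field has level $a_0$.

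Put $\EE_*(t)=\EE[\bar X]+\delta e(t)$ and $C_*=\max(3,\max e/\min e)$. We will construct motions $X_j$ with stress fields of size $2M_0$ and level $a_j$, such that
\begin{equation}\label{eq:gap}
a_j^{1.9}\le\EE_*-\EE[X_j]\le C_*a_j^{1.9}\qquad\text{on }J .
\end{equation}
This holds for $j=0$.

\subsection{The Iteration}

Write $a=a_j$ and $\tilde\Xi=a^{-250}\Xi_j$. Lemma~\ref{lem:main} gives a motion $\tilde X=\Th\circ X_j$ and a stress field $(\tilde u,\tilde F,\tilde p,\tilde R)$ of frequency $\tilde\Xi$, with $\|\tilde R\|\le Ca^5$ and $|\EE[\tilde X]-\EE[X_j]|\le Ca^2$. On $J$ define $\gamma(t)>0$ by
\[
\frac{\gamma^2}2\int_{\T^d}|\pr_{y_2}\tilde X|^2dy=\EE_*-\EE[\tilde X]-2a_{j+1}^{1.9}.
\]
The integral is bounded above, and it is at least $|\T^d|$ by Jensen's inequality. By \eqref{eq:gap} and $a_{j+1}^{1.9}=a^{2.09}$, the right side is comparable to $a^{1.9}$. So $\gamma$ is comparable to $a^{0.95}$ and has Lipschitz constant at most $C\tilde\Xi/a$.

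Extend $\gamma$ to $\R$, with the same upper bounds, so that it vanishes outside the $1/\tilde\Xi$-neighborhood of $J$. Let $\rho$ be its mollification at scale $a^4/\tilde\Xi$, so that $\|\rho-\gamma\|\le Ca^3$. Apply Lemma~\ref{lem:single} to $\tilde X$ with $h=\sin\theta\,e_2$, $K=C$, frequency $a^{-4}\tilde\Xi$, and $\la=\lceil a^{-9}\tilde\Xi\rceil$. Call the new motion $X_{j+1}$, and set $p_{j+1}=\tilde p$ and $R_{j+1}=\tilde R+E$.

By \eqref{eq:single2}, the new stress field has frequency $Ca^{-259}\Xi_j$ and $\|R_{j+1}\|\le Ca^5$. By \eqref{eq:param}, it has level $a_{j+1}$. By \eqref{eq:single3},
\[
\EE_*-\EE[X_{j+1}]=2a_{j+1}^{1.9}+O(a^3)\qquad\text{on }J,
\]
which gives \eqref{eq:gap} for $j+1$. Finally, \eqref{eq:ml1} and \eqref{eq:single1} give
\begin{equation}\label{eq:incr}
\|X_{j+1}-X_j\|+\|(u,F,p)_{j+1}-(u,F,p)_j\|\le Ca_j^{0.95}.
\end{equation}
The sum of these bounds tends to $0$ with $a_0$. So the size stays below $2M_0$ when $\delta$ is small, and the induction continues.

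\subsection{Passing to the Limit}\label{sec:limit}

The increments of $(u,F,p)$ in \eqref{eq:incr} have first derivatives bounded by $C\Xi_{j+1}=Ca_j^{-3300}$. By interpolation, their $C^\alpha$ norms are at most $Ca_j^\kappa$, where
\[
\kappa=0.95(1-\alpha)-3300\alpha>0.1 .
\]
Hence $(u_j,F_j,p_j)$ converges in $C^\alpha$ to a limit $(u,F,p)$. Also $X_j\to X$ uniformly and $DX_j=(u_j,F_j)\circ X_j$. It follows that $X_j\to X$ in $C^1$, and that $DX=(u,F)\circ X$ and $P=p\circ X$ belong to $C^\alpha$. The inverses $X_j^{-1}$ are uniformly Lipschitz, so $X$ is a motion.

By \eqref{eq:sf} and \eqref{eq:piola}, on $[0,T]$ we have
\[
\pr_t^2X_j-\Delta X_j+\dv\big((p_j\circ X_j)\cof\nabla X_j\big)=\dv\big((R_j\circ X_j)\cof\nabla X_j\big).
\]
Since $R_j\to0$ uniformly, $X$ solves \eqref{eq:el}. By \eqref{eq:gap}, $\EE[X]=\EE_*$ on $J$. All changes take place within time $2\sum_j\Xi_j^{-1}$ of $J$. This sum and $\|X-\bar X\|_{C^1}$ both tend to $0$ with $\delta$, which proves Theorem~\ref{thm:main}. \qed

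\section{Proof of Theorem \ref{thm:h} and Corollary \ref{cor:global}}\label{sec:pf2}

\subsection{Prestraining the material}

Extend $\bar X$ to all times as above, and let $(\bar u,\bar F)$ be its Eulerian pair. With $\mu=0$, the field $\bar\MM=\MM(\bar u,\bar F)$ has mean zero on $I_0=[0,T]$, because the momentum is constant. Let $\Delta^{-1}$ act on the mean zero part of a function, and put
\[
\bar p=-\Delta^{-1}\dv\bar\MM,\qquad\bar R=\chi_0(t)\,\nabla\Delta^{-1}(\bar\MM+\nabla\bar p).
\]
Here $\chi_0$ is a smooth cutoff, equal to $1$ on $J$ and supported in the $\epsilon/4$-neighborhood of $J$. The field $\bar\MM+\nabla\bar p$ vanishes at the times when $\bar X$ is a solution. So $(\bar u,\bar F,\bar p,\bar R)$ is a stress field, with an error that may be large.

Let $\chi_1(t)\in[0,1]$ be smooth, equal to $1$ on $\supp\chi_0$ and supported in the $\epsilon/2$-neighborhood of $J$. For a large integer $K$, apply Lemma~\ref{lem:single} to $\bar X$ with
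\[
h=\sin\theta\,e_2-\cos\theta\,e_3,\qquad\rho=K\chi_1,\qquad\la=K^4 .
\]
The parameters $M$ and $\Xi$ of that lemma, and all constants below, are independent of $K$. We obtain a motion $X_0$ with $\|X_0-\bar X\|\le CK^{-3}$, and a stress field $(u_0,F_0,\bar p,R_0)$ with $R_0=\bar R+E$ and $\|E\|\le CK^{-2}$.

Set $w(t)=1+\rho(t)$. The wave is circularly polarized, so $|\zeta_1|=\rho$ at every point. This is the only place where we use $d=3$. By \eqref{eq:single1}, $|F_0e_1|\ge\rho/C-C$. Also $|F_0|\ge1$, since $\det F_0=1$. Therefore
\begin{equation}\label{eq:weight}
|F_0|\ge w/C,\qquad|u_0|+|F_0|\le Cw,\qquad|R_0|\le CK^{-2}w^2 .
\end{equation}
The last bound holds because $w\ge K$ on the support of $\bar R$.

\subsection{Rescaling time}

Introduce the time $t'=\int_0^tw$, and regard
\[
(u_0/w,\ F_0/w,\ \bar p/w^2,\ R_0/w^2)
\]
as functions of $(t',x)$. Dividing \eqref{eq:sf} by $w^2$ shows that they form a stress field in the time $t'$, with damping $\mu=w^{-2}\,dw/dt$. By \eqref{eq:weight}, its size is bounded independently of $K$. By \eqref{eq:single2}, it has frequency $K^{10}$ when $K$ is large. Put $a_0=K^{-1/3}$. Then $a_0^{-3000}=K^{1000}$ and $a_0^{9/2}=K^{-3/2}$, so the field has level $a_0$ for large $K$.

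Now iterate Lemma~\ref{lem:main} alone, with the parameters \eqref{eq:param}. For large $K$, the levels are $a_j$ and the size at most doubles, by \eqref{eq:ml1}. The push-forward \eqref{eq:push} commutes with the rescaling. So in the original variables, the $j$-th pair is the Eulerian pair of the motion $X_j$ defined by $X_{j+1}=\Th_j\circ X_j$, and \eqref{eq:sf} holds on $[0,T]$ with $\mu=0$.

For fixed $K$, the rescaling preserves convergence in $C^\alpha$. The argument of Section~\ref{sec:limit} therefore shows that $X_j$ converges to a weak solution $X$ of class $C^{1,\alpha}$, and
\[
\|X-\bar X\|\le CK^{-3}+\sum_ja_j/\Xi_j .
\]
Since $w\ge1$, we have $X=\bar X$ and $p=\bar p$ at times farther than $\epsilon/2+\sum_j\Xi_j^{-1}$ from $J$. Taking $K$ large proves Theorem~\ref{thm:h}. \qed

\subsection{Proof of Corollary \ref{cor:global}}

Equation \eqref{eq:el} is invariant under $X\mapsto X+tv$ for constant $v$, so we may assume that $X_*$ has zero momentum. Choose a smooth function $\beta:[0,1]\to[-\tau,\tau]$ with $\beta(t)=t$ near $0$ and $\beta(t)=t-1$ near $1$. The motion $\bar X(t)=X_*(\beta(t))$ has zero momentum and solves \eqref{eq:el} outside a compact subinterval of $(0,1)$.

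Theorem~\ref{thm:h} gives a weak solution on $[0,1]$ that equals $X_*(t)$ near $t=0$ and $X_*(t-1)$ near $t=1$. Near both endpoints its pressure is the mean zero pressure of $X_*$. Its periodic extension in time is thus a global solution of class $C^{1,\alpha}$, equal to $X_*$ near $t=0$.

This solution is smooth on an interval of small positive times. Applying Theorem~\ref{thm:main} inside that interval, with different values of $\delta$, gives infinitely many solutions. \qed

\section{Concluding Discussion}\label{sec:end}

The plane waves of \eqref{eq:el} obey a linear equation, but the system is not rigid. The vanishing of self-interference found in \cite{IV} rules out a quadratic mechanism here. It also removes the resonances that would have hidden the quartic one, and it allows the large waves that lead to the $h$-principle.

We leave the following questions open.
\begin{enumerate}
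\item What is the largest exponent for which a $C^{1,\alpha}$ solution can fail to conserve energy? Our scheme is limited by its many serial steps, and by the fact that an error $R$ requires waves of amplitude $|R|^{1/4}$.
\item Does Theorem~\ref{thm:h} hold in two dimensions? Shear waves have only one polarization there, so our prestraining wave has nodes.
\item Does every smooth initial state have a global weak solution whose energy never exceeds its initial value?
\end{enumerate}

\end{document}
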